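# Cardinality quantifiers need not be compact or axiomatizable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the logic with the quantifier "there exist at least $\aleph_2$ many" can fail both countable compactness and recursive axiomatizability. Under Martin's Maximum it has a sentence whose only model is $(H(\omega_2),\in)$. Both failures can be forced at the successor of any uncountable regular cardinal below a weakly compact cardinal. From a supercompact cardinal we also obtain a model of GCH in which a pair of cardinals is countably compact only when one of three theorems from the 1960s says that it is. These results answer two questions of Shelah.

## 1. Introduction

Let $\mathcal L(Q_\alpha)$ be first-order logic with Mostowski's quantifier "there exist at least $\aleph_\alpha$ many" [Mo]. For infinite cardinals $\lambda>\mu$, a *$(\lambda,\mu)$-model* is a structure of size $\lambda$ in which a distinguished predicate $P$ has size $\mu$. A logic is *countably compact* if every finitely satisfiable countable theory is satisfiable. The pair $(\lambda,\mu)$ is countably compact if this holds for first-order theories and $(\lambda,\mu)$-models.

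### Previous results

The logic $\mathcal L(Q_1)$ is countably compact and recursively axiomatizable (Fuhrken [F1], Vaught [V1], Keisler [Ke]). The same holds for $\mathcal L(Q_{\alpha+1})$ if $\aleph_\alpha^{<\aleph_\alpha}=\aleph_\alpha$ (Chang [Ch]), and for every $\alpha$ if $V=L$ (Jensen [Jen]). In ZFC, the pair $(\lambda,\mu)$ is countably compact in three classical cases:

- **(K1)** $(\lambda,\mu)=(\aleph_1,\aleph_0)$ (Vaught; see [MV]).
- **(K2)** $\mu^{\aleph_0}=\mu$ (Fuhrken [F2]).
- **(K3)** $\lambda\ge\beth_\omega(\mu)$ (Vaught [V2]).

Mitchell [Mi] showed that $\mathcal L(Q_2)$ can have more valid sentences than $\mathcal L(Q_1)$. This left its compactness and axiomatizability open.

The strongest previous incompactness result I know is Shelah's [S2]. Consistently, $2^{\aleph_0}\ge\aleph_n$ and $(\aleph_n,\aleph_0)$ is not countably compact. This is proved for $n\ge4$ and outlined for $n=2,3$. It shows that a logic with several cardinality quantifiers can be incompact. Shelah asks whether incompactness is possible for $(\aleph_2,\aleph_1)$, and for $(\aleph_{\omega+1},\aleph_\omega)$ under GCH [S2, Questions 5.7(1) and 5.8(1)]. His sequel [S3] leaves open whether any pair $(\mu^+,\mu)$ can be incompact.

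An older problem asks whether some $\mathcal L(Q_\alpha)$ with $\alpha>0$ can fail to be recursively axiomatizable. It is recorded in [Sc, p. 199] and was reported as apparently still open in 2022 [Ken].

### New results

Let $\mathcal N=(\omega,\mathcal P(\omega),+,\cdot,\in)$ be the standard model of second-order arithmetic. Call a logic **wild** if it has a satisfiable sentence $\varphi$ such that fixed first-order formulas define a copy of $\mathcal N$ in every model of $\varphi$. Call a pair $(\lambda,\mu)$ wild if the same holds for a first-order $\varphi$ and its $(\lambda,\mu)$-models.

Wildness refutes countable compactness: add to $\varphi$ a constant for an integer greater than $0,1,2,\dots$. It also reduces the theory of $\mathcal N$ to the set of valid sentences. That set is therefore not recursively enumerable, nor even definable in second-order arithmetic.

For regular $\omega_1\le\theta<\kappa$ we use the following form of stationary reflection.

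> $\mathrm R(\kappa,\theta)$: for every stationary $X\subseteq[\kappa]^{\omega}$ there is $W$ such that $\theta\subseteq W\subseteq\kappa$, $\operatorname{cf}(\sup W)=\theta$, and $X\cap[W]^\omega$ is stationary in $[W]^\omega$.

**Theorem A.**

1. If $\mathrm R(\omega_2,\omega_1)$ holds and CH fails, then $\mathcal L(Q_2)$ and $(\aleph_2,\aleph_1)$ are wild. Thus, under $\mathrm R(\omega_2,\omega_1)$, countable compactness and recursive axiomatizability of $\mathcal L(Q_2)$ are each equivalent to CH.
2. Under Martin's Maximum, $\mathcal L(Q_2)$ is wild, and one of its sentences characterizes $(H(\omega_2),\in)$ up to isomorphism. Its set of valid sentences is many-one equivalent to the $\Pi^1_1$ theory of that structure.

**Theorem B.** Let $\mu=\aleph_\alpha$ be regular and uncountable, with a weakly compact cardinal above it. In a forcing extension preserving all cardinals $\le\mu$, both $\mathcal L(Q_{\alpha+1})$ and $(\mu^+,\mu)$ are wild.

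**Theorem C.** If a supercompact cardinal is consistent, then so is GCH together with the following.

1. A pair is countably compact if and only if it satisfies (K1), (K2) or (K3). All other pairs are wild, including $(\aleph_2,\aleph_0)$ and $(\aleph_{\omega+1},\aleph_\omega)$.
2. $\mathcal L(Q_{\alpha+1})$ is wild whenever $\aleph_\alpha$ is singular of cofinality $\omega$.

Some large cardinal hypothesis is necessary: if $L$ has no inaccessible cardinal, then all pairs $(\mu^+,\mu)$ are countably compact [S2, §0]. I do not determine the exact consistency strengths.

### Method

Veličković [Ve], using an argument related to Gitik's [Gi], showed that under Martin's Maximum an inner model with the correct $\omega_2$ contains every real. We prove a theorem of this kind for possibly ill-founded models whose ordinals are $\mu^+$-like. Reflection forces such a model to code $\mu^{\aleph_0}$ different $\omega$-sequences below one of its ordinals. A nonstandard integer would put each of these inside an internally finite sequence, and there are only $\mu$ of those.

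Section 3 adapts Veličković's game argument. The new difficulty is that a cut in an ill-founded model need not have a supremum. Section 4 handles this by running Todorčević's walks [To] towards the cut.

## 2. The standardness theorem

In Sections 2–5, $\theta$ is regular, $\omega_1\le\theta\le\mu$, and $\kappa=\mu^+$. Write $S^\kappa_\theta=\{\delta<\kappa:\operatorname{cf}\delta=\theta\}$.

A **$\theta$-frame** on $\kappa$ is a family $T$ of subsets of $\kappa$ with these properties.

- **(F1)** $T$ contains all finite subsets of $\kappa$ and is closed under initial segments. Its members have order type at most $\mu$.
- **(F2)** $|T\cap\mathcal P(\beta)|\le\mu$ for every $\beta<\kappa$.
- **(F3)** Every $\beta<\kappa$ of cofinality greater than $\theta$ has a cofinal subset in $T$.
- **(F4)** If $\theta>\omega_1$, every subset of $\kappa$ of size less than $\theta$ is contained in a member of $T$.

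A *partial square* on $\Gamma\subseteq\kappa$ is a sequence $\langle C_\beta:\beta\in\Gamma\rangle$ such that $C_\beta$ is club in $\beta$ of order type at most $\mu$, and $C_\beta\cap\gamma=C_{\beta'}\cap\gamma$ whenever $\gamma$ is a limit point of both sets.

**Lemma 1.**

1. $[\omega_2]^{<\omega}$ is an $\omega_1$-frame on $\omega_2$.
2. If $\mu$ is regular, there is a $\mu$-frame on $\kappa$.
3. If $\{\beta<\kappa:\operatorname{cf}\beta\ge\omega_2\}$ carries a partial square, there is an $\omega_1$-frame on $\kappa$.

*Proof.* Part 1 is immediate.

For part 2 we may assume $\mu\ge\omega_2$. The argument follows Shelah's construction of partial squares [S1]. Fix surjections $f_\alpha:\mu\to\alpha$ for $0<\alpha<\kappa$. Let $T_0$ consist of those $x\in[\kappa]^{<\mu}$ that contain the supremum of each of their nonempty countable subsets and that, for some $\zeta<\mu$, satisfy
$$x\cap\alpha=f_\alpha[\zeta]\quad\text{for all nonzero }\alpha\in x.$$
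If such an $x$ has a maximum, it is determined by that maximum and $\zeta$. A nonempty $x\in T_0$ with no maximum has a supremum of uncountable cofinality. Two such sets with the same supremum meet cofinally, so they are equal if they have the same $\zeta$. Hence at most $\mu$ members of $T_0$ have any given supremum.

Let $T$ consist of the finite sets and the initial segments of members of $T_0$. Each such initial segment is a member of $T_0$, possibly with its maximum removed. This gives (F1) and (F2), and (F3) is vacuous.

For (F4), start with any $x_0\in[\kappa]^{<\mu}$. Build increasing sequences of sets $x_i\in[\kappa]^{<\mu}$ and ordinals $\zeta_i<\mu$, for $i<\omega_1$. Require that $x_{i+1}$ contain all limit points of $x_i$, and that
$$x_i\cap\alpha\subseteq f_\alpha[\zeta_i]\subseteq x_{i+1}\quad\text{for all nonzero }\alpha\in x_i.$$
Then $\bigcup_i x_i\in T_0$, with $\zeta=\sup_i\zeta_i$.

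For part 3, take the finite sets and all initial segments of the sets $C_\beta$. By coherence, an infinite initial segment is determined by its largest limit point and a finite set. This gives (F2), and the other clauses are clear. ∎

Given a frame $T$, put $\mathcal H=(H(\kappa),\in,T,\theta,\mu)$. Let $\sigma$ be a conjunction of finitely many sentences true in $\mathcal H$, including the following:

- (F1), (F3), (F4), and "$T\cap\mathcal P(a)$ is a set for every ordinal $a$";
- "every set injects into $\mu$", and whichever of "$\theta=\omega_1$" and "$\theta>\omega_1$" is true;
- "$T$ consists of the finite sets of ordinals", if that is true;
- enough set theory without the power set axiom for the internal constructions in Sections 4 and 5.

There are finitely many such constructions, each given by a fixed formula, so a finite conjunction suffices. In a model $M$ of $\sigma$ we identify each element with the set of its $M$-members.

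**Theorem 2 (Standardness).** Assume $\mathrm R(\kappa,\theta)$, and let $T$ be a $\theta$-frame on $\kappa$. Let $M\models\sigma$, with $|\mathrm{Ord}^M|=\kappa$ and $|\mu^M|\le\mu$. Suppose that either

- **(a)** $\mu^{\aleph_0}>\mu$, or
- **(b)** $\mu=\omega_1$, $T=[\omega_2]^{<\omega}$, and $\omega^M$ is countable.

Then the integers of $M$ are standard, and $M$ contains every subset of $\omega$.

The proof occupies Sections 3–5. We first record its consequence for logic.

**Corollary 3.**

1. Suppose $\mathrm R(\kappa,\theta)$ holds, $\kappa$ has a $\theta$-frame, and $\mu^{\aleph_0}>\mu=\aleph_\alpha$. Then $\mathcal L(Q_{\alpha+1})$ and all pairs $(\mu^{+n},\mu)$ with $1\le n<\omega$ are wild.
2. $\mathrm R(\omega_2,\omega_1)$ implies that $(\aleph_n,\aleph_0)$ is wild for $2\le n<\omega$.

*Proof.* For the logic, use the sentence
$$\sigma\ \wedge\ Q_{\alpha+1}x\,(x\text{ is an ordinal})\ \wedge\ \neg Q_{\alpha+1}x\,(x\in\mu).\tag{1}$$
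It holds in $\mathcal H$. In any model of it, each ordinal has at most $\mu$ predecessors, so there are exactly $\kappa$ ordinals. Theorem 2(a) applies.

For a pair $(\nu^{+n},\nu)$, use predicates $P=P_0\subseteq\dots\subseteq P_n$, where $P_n$ is the universe. Say that each $P_{i+1}$ has a linear order in which the predecessors of each point inject into $P_i$, uniformly by a binary function. In a $(\nu^{+n},\nu)$-model this forces $|P_i|=\nu^{+i}$.

For part 1, add that $P_1$ carries a model of $\sigma$ whose $\mu$ and whose ordinals are in bijection with $P_0$ and $P_1$ respectively. For part 2, use the frame $[\omega_2]^{<\omega}$. Add that $P_2$ carries a model of $\sigma$ whose $\omega$, $\omega_1$ and ordinals are in bijection with $P_0$, $P_1$ and $P_2$ respectively.

An elementary submodel of $\mathcal H$ of size $\kappa$ that includes $\kappa$ yields a model of the required type. Now apply Theorem 2(a) or 2(b). ∎

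## 3. A consequence of reflection

**Lemma 4.** Assume $\mathrm R(\kappa,\theta)$. Let $E\subseteq\kappa$ be club and let $S\subseteq S^\kappa_\theta$ be stationary. For each $\delta\in E\cap S^\kappa_\theta$, let $D_\delta$ be a cofinal subset of $\delta$ such that
$$D_\delta\cap\varepsilon\text{ is bounded in }\varepsilon\quad\text{for all }\varepsilon\in S\cap\delta.\tag{2}$$
Then there are $\gamma_0<\gamma_1<\cdots$ with supremum $\gamma<\kappa$ and the following property. For every infinite $A\subseteq\omega$ there is a set $\Delta_A\subseteq (E\cap S^\kappa_\theta)\setminus(\gamma+1)$ of size $\mu^{\aleph_0}$ such that:

- **(i)** for $\delta\in\Delta_A$, the set $D_\delta\cap[\gamma_0,\gamma)$ is cofinal in $\gamma$ and contained in $\bigcup_{n\in A}[\gamma_n,\gamma_{n+1})$;
- **(ii)** for distinct $\delta,\delta'\in\Delta_A$, the set $D_\delta\cap D_{\delta'}\cap\gamma$ is bounded in $\gamma$.

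*Proof.* **Step 1: a club of good sets.** Call $x\in[\kappa]^\omega$ *good* if there is $\delta\in E\cap S^\kappa_\theta$ above $\sup x$ such that $D_\delta\cap\sup x$ is cofinal in $\sup x$ and
$$D_\delta\cap\varepsilon\subseteq\sup(x\cap\varepsilon)\quad\text{for all }\varepsilon\in x\cap S.$$
We claim that the good sets contain a club.

Suppose not. Fix cofinal maps $c_\varepsilon:\theta\to\varepsilon$ for $\varepsilon\in S$. Let $X$ be the stationary set of those $x$ that are not good and are closed under the functions
$$\alpha\mapsto\min(E\setminus(\alpha+1)),\qquad(\varepsilon,i)\mapsto c_\varepsilon(i).$$
Let $W$ be given by $\mathrm R(\kappa,\theta)$. Every finite subset of $W$ lies in a member of $X\cap[W]^\omega$, so $W$ is closed under both functions. Hence $W$ has no maximum and $\delta=\sup W$ lies in $E\cap S^\kappa_\theta$. Since $\theta\subseteq W$, the set $W\cap\varepsilon$ is cofinal in each $\varepsilon\in W\cap S$.

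For $\alpha\in W$, choose $u(\alpha)\in W$ such that $D_\delta$ meets the interval $(\alpha,u(\alpha))$. For $\varepsilon\in W\cap S$, use (2) to choose $v(\varepsilon)\in W\cap\varepsilon$ with $D_\delta\cap\varepsilon\subseteq v(\varepsilon)$. Some $x\in X\cap[W]^\omega$ is closed under $u$ and $v$. Then $\delta$ witnesses that $x$ is good, a contradiction.

We can therefore fix $F:\kappa^{<\omega}\to\kappa$ such that every $x\in[\kappa]^\omega$ closed under $F$ is good.

**Step 2: a game.** In round $n<\omega$, player I plays $\eta_n<\kappa$, and II replies with $\zeta_n<\kappa$. Then I plays some $\varepsilon_n\in S$ that is closed under $F$ and exceeds all ordinals played so far. Let $x$ be the closure of $\{\varepsilon_n:n<\omega\}$ under $F$. Player I wins if $x\cap\varepsilon_n\subseteq\eta_n$ for all $n$.

A loss for I is witnessed at a finite stage, so the game is determined by the Gale–Stewart theorem.

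Let $\tau$ be a strategy for II, viewed as a function of I's previous moves. Choose $\varepsilon_0<\varepsilon_1<\cdots$ in $S$, each closed under $F$ and $\tau$, and form $x$. Since $x$ is countable and $\operatorname{cf}\varepsilon_n>\omega$, there are $\eta_n<\varepsilon_n$ with $x\cap\varepsilon_n\subseteq\eta_n$. These moves are legal against $\tau$, and they defeat it. So I has a winning strategy, which we fix.

Let $\gamma_0$ be its first move $\eta_0$. A sequence $p=\langle\zeta_0,\dots,\zeta_n\rangle$ of moves of II determines the interval $I_p=[\varepsilon_n,\eta_{n+1})$. This interval is nonempty, since the strategy wins, and it lies above $\zeta_n$.

Let II play $z\in\kappa^\omega$. The resulting $x$ is good, with some witness $\delta(z)$, and $\sup x=\sup_n\varepsilon_n$. By goodness and the winning condition, $D_{\delta(z)}$ misses every interval $[\eta_n,\varepsilon_n)$. Therefore
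$$D_{\delta(z)}\cap[\gamma_0,\sup x)\ \text{ is a cofinal subset of }\ \bigcup_{k\ge1}I_{z\restriction k}.\tag{3}$$

**Step 3: many plays with the same supremum.** We define $\gamma_n$ and sets $Y_n\subseteq\kappa^{<\omega}$ of size at most $\mu$, starting with $Y_0=\{\emptyset\}$.

For each $(p,i)\in Y_n\times\mu$, choose a one-step extension $p*_ni$ of $p$, so that the intervals $I_{p*_ni}$ are pairwise disjoint and lie above $\gamma_n$. This can be done recursively because $\kappa=\mu^+$ is regular. Let $\gamma_{n+1}<\kappa$ lie above all these intervals. Let $Y_{n+1}$ be $Y_n$ together with all the sequences $p*_ni$. Put $\gamma=\sup_n\gamma_n$.

Given $A=\{n_0<n_1<\cdots\}$ and $r\in\mu^\omega$, put
$$p_0=\emptyset,\qquad p_{k+1}=p_k*_{n_k}r(k),\qquad z_r=\bigcup_kp_k.$$
Since $I_{p_{k+1}}\subseteq[\gamma_{n_k},\gamma_{n_k+1})$, this play has supremum $\gamma$. By (3), the ordinal $\delta(z_r)>\gamma$ satisfies (i).

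If $r\ne r'$, the corresponding pairs $(p_k,r(k))$ and $(p'_k,r'(k))$ differ from the first disagreement onwards. From then on the two plays use disjoint intervals. So $D_{\delta(z_r)}\cap D_{\delta(z_{r'})}\cap\gamma$ is bounded in $\gamma$, and in particular $\delta(z_r)\ne\delta(z_{r'})$. Take $\Delta_A=\{\delta(z_r):r\in\mu^\omega\}$. ∎

## 4. Cuts in an ill-founded model

Fix $M\models\sigma$ with $|\mathrm{Ord}^M|=\kappa$ and $|\mu^M|\le\mu$. This section does not use reflection. Write $O=\mathrm{Ord}^M$.

Every element of $M$ has at most $\mu$ members. In particular, for each $a\in O$ there are at most $\mu$ predecessors of $a$, at most $\mu$ members of $T^M$ contained in $a$, and at most $\mu$ $M$-finite sequences from $a$. The order $O$ therefore has cofinality $\kappa$.

A subset of $O$ is *internal* if it is an element of $M$. An internal set is *small* if $M$ says that its size is less than $\theta^M$. A *cut* is a nonempty proper initial segment of $O$ with no maximum.

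A family of internal sets *approaches* a cut $K$ if there is a cofinal set $B\subseteq K$, possibly external, such that $B\cap a$ belongs to the family for every $a\in K$. Call $K$ *thin* if $T^M$ approaches it.

**Lemma 5.** Let $K$ be a cut and let $b\in O\setminus K$. Let $\langle C_\beta:0<\beta\le b\rangle$ be a sequence in $M$, with each $C_\beta$ a cofinal subset of $\beta$. Then either some $C_\beta\cap K$ is cofinal in $K$, or the $M$-finite sets approach $K$.

*Proof.* Work first in $M$. The walk from $b$ to $\alpha\le b$ starts at $b$ and steps from $\beta>\alpha$ to $\min(C_\beta\setminus\alpha)$. It reaches $\alpha$ in finitely many steps. Let $w(\alpha)$ be the set of ordinals visited. A step that lands at or above $\alpha'\ge\alpha$ is unchanged when the target is raised to $\alpha'$. Hence
$$\beta\in w(\alpha)\text{ and }\alpha\le\alpha'\le\beta\quad\Longrightarrow\quad w(\alpha')\setminus\beta=w(\beta).\tag{4}$$
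For $\beta\le b$, let $\ell(\beta)$ be the least $\alpha$ with $\beta\in w(\alpha)$. By (4), $\beta\in w(\alpha)$ exactly when $\ell(\beta)\le\alpha\le\beta$.

Now work outside $M$, and put
$$U=\{\beta\le b:\beta\notin K\text{ and }\ell(\beta)\in K\}.$$
This set contains $b$. If $\beta<\beta'$ are in $U$, both lie in $w(\alpha)$ for all large enough $\alpha\in K$, so $\beta'\in w(\beta)$ by (4). Conversely, if $\beta\in U$ and $\beta'\in w(\beta)\subseteq w(\ell(\beta))$, then $\ell(\beta')\le\ell(\beta)$ and $\beta'\in U$. Thus
$$U\setminus\beta=w(\beta)\text{ for }\beta\in U,\quad\text{and }\ell\text{ is non-increasing on }U.\tag{5}$$

Assume that no $C_\beta\cap K$ is cofinal in $K$. Then $U$ has no least element. Indeed, given $\beta\in U$, choose $\alpha\in K$ above $\ell(\beta)$ and above $C_\beta\cap K$. The walk to $\alpha$ visits $\beta$. Its next point lies outside $K$, and hence in $U$.

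Suppose first that $B=\ell[U]$ is cofinal in $K$. Given $a\in K$, choose $\beta\in U$ with $\ell(\beta)\ge a$. By (5), $B\cap a=\ell[w(\beta)]\cap a$, which is $M$-finite. So $B$ is as required.

Otherwise some $\alpha\in K$ bounds $\ell[U]$, and then $U=w(\alpha)\setminus K$. If $w(\alpha)\cap K$ were contained in some $a\in K$, then $U=w(\alpha)\setminus a$ would be internal and would have a least element. So $B=w(\alpha)\cap K$ is cofinal in $K$. For $a\in K$, the set $B\cap a=w(\alpha)\cap a$ is $M$-finite. ∎

**Lemma 6.** If a cut $K$ is not thin, then:

1. the small sets approach $K$;
2. $s\cap K$ is bounded in $K$ for every small set $s$.

*Proof.* Fix $b\in O\setminus K$. In $M$, choose cofinal sets $C_\beta\subseteq\beta$ for $0<\beta\le b$. By (F3) we can take each of them either in $T$ or of order type at most $\theta$.

Since $T^M$ contains the $M$-finite sets of ordinals, Lemma 5 gives some $C_\beta\cap K$ cofinal in $K$. Since $T^M$ is closed under internal initial segments and $K$ is not thin, $C_\beta\notin T^M$. For $a\in K$, the set $C_\beta\cap a$ is a proper initial segment of $C_\beta$, and so is small. This proves part 1.

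For part 2, suppose that $s$ is small and $s\cap K$ is cofinal in $K$. If $\theta>\omega_1$, then $s$ is contained in a member of $T^M$ by (F4). This makes $K$ thin, a contradiction.

If $\theta=\omega_1$, let $e:\rho\to s$ be the increasing enumeration of $s$ in $M$. Then $K'=e^{-1}[K]$ is a cut and $\rho\notin K'$. Since $\rho$ is countable in $M$, we can apply Lemma 5 to $K'$ with $b=\rho$ and with every $C_\beta$ of order type at most $\omega^M$. In both alternatives of that lemma, the $M$-finite sets approach $K'$. Applying $e$ shows that they approach $K$, again a contradiction. ∎

Fix a strictly increasing cofinal sequence $\langle a_\xi:\xi<\kappa\rangle$ in $O$. Define
$$\pi(a)=\min\{\xi:a\le a_\xi\},\qquad O_\xi=\{a\in O:\pi(a)<\xi\}.$$
The map $\pi:O\to\kappa$ is monotone, $\pi(a_\xi)=\xi$, and $O_\xi\subseteq a_\xi$. For a limit ordinal $\delta$, the set $O_\delta$ is a cut. A subset of $O_\delta$ is cofinal in it exactly when its image under $\pi$ is cofinal in $\delta$. Put
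$$\Theta=\{\delta\in S^\kappa_\theta:O_\delta\text{ is thin}\}.$$

**Lemma 7.** There are cofinal sets $D_\delta\subseteq\delta$ of order type $\theta$, for $\delta\in\Theta$, such that for every $\gamma<\kappa$,
$$|\{D_\delta\cap\gamma:\delta\in\Theta,\ \delta>\gamma\}|\le\mu.$$

*Proof.* Fix an external injection $g:\mu^M\to\mu$. For each ordinal $\rho\le\mu$ of cofinality $\theta$, fix a cofinal set $e_\rho\subseteq\rho$ of order type $\theta$.

Let $B$ witness that $O_\delta$ is thin. The map $o(b)=\operatorname{otp}^M(B\cap b)$ is an order isomorphism from $B$ onto an initial segment $J$ of $\mu^M$. Put
$$R=\{i\in J: g(i)<g(j)\text{ for all }j\in J\text{ with }j>i\}.$$
Minimizing $g$ on final segments of $J$ shows that $R$ is cofinal in $J$. Since $g$ is increasing on $R$, this set is well-ordered. Its order type $\rho$ is at most $\mu$ and has cofinality $\theta$. For $i\in R$,
$$\{j\in R:j\le i\}=\{j\le i:g(j)<g(j')\text{ whenever }j<j'\le i\}.\tag{6}$$
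The right side depends only on $i$.

Let $B'$ consist of those $b\in B$ such that $o(b)$ is the $\xi$th element of $R$ for some $\xi\in e_\rho$. Then $D_\delta=\pi[B']$ is cofinal in $\delta$ and has order type $\theta$.

Fix $\gamma<\delta$. Let $t=B\cap a_\gamma\in T^M$, and choose $i\in R$ above $o[t]$. By (6), the triple $(t,i,\rho)$ determines $B'\cap O_\gamma$, and hence $D_\delta\cap\gamma$. For fixed $\gamma$ there are at most $\mu$ such triples. ∎

## 5. Proof of Theorem 2

Keep the notation of Section 4, and put $\Sigma=S^\kappa_\theta\setminus\Theta$. For $\delta\in\Theta$, take $D_\delta$ from Lemma 7. For $\delta\in\Sigma$, let $B_\delta$ witness that the small sets approach $O_\delta$, and put $D_\delta=\pi[B_\delta]$.

**Applying reflection.** If $\Sigma$ is stationary, let $S=\Sigma$ and $E=\kappa$. Otherwise let $S=S^\kappa_\theta$, and let $E$ be a club disjoint from $\Sigma$.

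We check (2) for $\delta\in E\cap S^\kappa_\theta$ and $\varepsilon\in S\cap\delta$. If $\delta\in\Theta$, then $|D_\delta\cap\varepsilon|<\theta=\operatorname{cf}\varepsilon$. If $\delta\in\Sigma$, then $S=\Sigma$, so $O_\varepsilon$ is not thin. Since $B_\delta\cap a_\varepsilon$ is small, Lemma 6(2) shows that $B_\delta\cap O_\varepsilon$ is bounded in $O_\varepsilon$. Thus (2) holds in both cases.

Let $\gamma_n$, $\gamma$ and $\Delta_A$ be given by Lemma 4. We claim that for every infinite $A\subseteq\omega$,
$$|\Delta_A\cap\Sigma|=\mu^{\aleph_0}.\tag{7}$$
In case (a), the sets $D_\delta\cap\gamma$ for $\delta\in\Delta_A$ are distinct, so Lemma 7 gives $|\Delta_A\cap\Theta|\le\mu<\mu^{\aleph_0}$. In case (b), any witness $B$ to thinness injects into the countable set $\omega^M$ by $b\mapsto|B\cap b|^M$. So no cut of cofinality $\omega_1$ is thin, and $\Theta$ is empty. This proves (7).

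**Internal sequences.** Let $A\subseteq\omega$ be infinite and coinfinite, and let $\delta\in\Delta_A\cap\Sigma$. We claim that $M$ contains a function $t:\omega^M\to a_\gamma$ such that, for some $n_0<n_1<\cdots$ in $A$,
$$\pi(t(k))\in D_\delta\cap[\gamma_{n_k},\gamma_{n_k+1})\quad\text{for all standard }k.\tag{8}$$

By (7), choose $\delta'\in\Delta_{\omega\setminus A}\cap\Sigma$. The sets $d=B_\delta\cap a_\gamma$ and $d'=B_{\delta'}\cap a_\gamma$ are internal. Define by recursion in $M$:

- $t(0)$ is the least element of $d$ above $a_{\gamma_0}$;
- $t'(k)$ is the least element of $d'$ above $t(k)$;
- $t(k+1)$ is the least element of $d$ above $t'(k)$.

Use the value $0$ whenever the required element does not exist.

Both $d$ and $d'$ meet $O_\gamma$ cofinally. By external induction, at every standard stage the required element exists and lies in $O_\gamma$. By Lemma 4(i), $\pi(t(k))$ lies in an interval $[\gamma_n,\gamma_{n+1})$ with $n\in A$, while $\pi(t'(k))$ lies in one with $n\notin A$. Since $t(k)<t'(k)<t(k+1)$, the indices strictly increase. This proves (8).

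**Every real is coded.** Let $r\subseteq\omega$. We find an internal $y\subseteq\omega^M$ whose standard elements are exactly those of $r$.

Take $t$ and $\langle n_k:k<\omega\rangle$ as in (8), with $A$ the set of even numbers. Put
$$m_j=2^j+\sum_{i\in r,\ i<j}2^i.$$
These numbers strictly increase. Apply (8) again, now to the set $\{n_{2m_j+1}:j<\omega\}$, and call the resulting function $u$.

For standard $k$, the ordinals $\pi(u(k))$ and $\pi(t(2m_j+1))$ lie in the same interval $[\gamma_n,\gamma_{n+1})$ for some $j=j(k)\ge k$. Hence
$$t(2m_j)<u(k)<t(2m_j+2).$$
In $M$, let $v(k)$ be the least $m$ with $u(k)<t(2m+2)$, or $0$ if there is none. Then $v(k)=m_{j(k)}$ for standard $k$. The following internal set is as required:
$$y=\{i\in\omega^M:\text{the coefficient of }2^i\text{ in the binary expansion of }v(i+1)\text{ is }1\}.$$

**The integers are standard.** Suppose that $N\in\omega^M$ is nonstandard.

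In case (b), assign to each $r\subseteq\omega$ the integer of $M$ whose binary expansion codes $y\cap N$. This injects $\mathcal P(\omega)$ into the countable set $\omega^M$, a contradiction.

In case (a), let $A$ be the set of even numbers. Choose $t_\delta$ as in (8) for each $\delta\in\Delta_A\cap\Sigma$. By (7) there are more than $\mu$ such $\delta$. But there are at most $\mu$ $M$-finite sequences from $a_\gamma$. So $t_\delta\restriction N=t_{\delta'}\restriction N$ for some $\delta\ne\delta'$. The ordinals $\pi(t_\delta(k))$, for standard $k$, then lie in $D_\delta\cap D_{\delta'}$ and are cofinal in $\gamma$. This contradicts Lemma 4(ii).

Thus $\omega^M$ is standard, and by the coding above $M$ contains every subset of $\omega$. ∎

## 6. Proofs of Theorems A, B and C

We use the following theorem of Foreman, Magidor and Shelah ([FMS]; see also [Jec, Chapter 37]). Its conclusion holds under Martin's Maximum, and also after forcing with $\mathrm{Col}(\omega_1,{<}\chi)$ for a supercompact $\chi$.

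> For every regular $\kappa\ge\omega_2$ and every stationary $X\subseteq[H(\kappa)]^\omega$, there is a continuous $\in$-chain $\langle N_i:i<\omega_1\rangle$ of countable elementary submodels of $H(\kappa)$ such that $\{i:N_i\in X\}$ is stationary.

This implies $\mathrm R(\kappa,\omega_1)$: lift a stationary subset of $[\kappa]^\omega$ to $[H(\kappa)]^\omega$, and take $W=\kappa\cap\bigcup_iN_i$.

### Proof of Theorem A

Part 1 follows from Lemma 1(1) and Corollary 3(1). The positive direction under CH is Chang's theorem.

For part 2, recall that Martin's Maximum also implies $\mathrm{MA}_{\aleph_1}$ and $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$ [FMS]. So part 1 applies.

Use sentence (1) with $\theta=\mu=\omega_1$ and $T=[\omega_2]^{<\omega}$. These are all definable from $\in$. Include in $\sigma$ extensionality, foundation, the existence of transitive closures and Mostowski collapses, and the existence of an almost disjoint sequence $\langle y_\xi:\xi<\omega_1\rangle$ of infinite subsets of $\omega$. Let $M$ be a model of the resulting sentence.

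By Theorem 2, $M$ has standard integers and contains every real. Each of its countable ordinals is isomorphic in $M$ to an ordering of a subset of $\omega$, and so is truly well-ordered. Also $\omega_1^M$ is uncountable, since otherwise $M$ would have at most $\aleph_1$ ordinals. Hence $\omega_1^M\cong\omega_1$.

By almost disjoint coding under $\mathrm{MA}_{\aleph_1}$, every subset of $\omega_1$ has the form $\{\xi:y\cap y_\xi\text{ is infinite}\}$ for some $y\subseteq\omega$. So $M$ contains every subset of $\omega_1$. Since each element of $M$ injects into $\omega_1$ inside $M$, the model contains every subset of each of its elements.

An infinite descending $\in^M$-sequence would lie in a transitive set of $M$. Its range would then belong to $M$, contradicting foundation. So we may take $M$ to be transitive, and then $M\subseteq H(\omega_2)$. Finally, $M$ contains every well-founded extensional relation on a subset of $\omega_1$, together with its collapse. Hence $M=H(\omega_2)$.

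Let $\varphi$ be this categorical sentence. A statement $\forall X\,\psi(X)$, with $\psi$ first-order, holds in $H(\omega_2)$ exactly when $\varphi\to\psi(X)$ is valid. Conversely, by the downward Löwenheim–Skolem theorem for $\mathcal L(Q_2)$, validity can be tested on structures whose universe is a subset of $H(\omega_2)$. There $Q_2x\,\psi$ says that $\{x:\psi\}$ is not an element of $H(\omega_2)$, which is a first-order condition. This effectively translates validity into $\Pi^1_1$ truth. ∎

### Proof of Theorem B

For inaccessible $\kappa>\mu$, let $\mathbb M_\kappa$ be Mitchell's forcing that adds $\kappa$ Cohen reals and makes $\kappa$ the successor of $\mu$. We use its standard properties ([Mi], [Ab]; see also [Ja] for general $\mu$).

- $\mathbb M_\kappa\subseteq V_\kappa$ is $\kappa$-c.c., preserves cardinals and cofinalities up to $\mu$, and forces $2^{\aleph_0}=\kappa=\mu^+$.
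- For inaccessible $\delta\in(\mu,\kappa)$, the forcing $\mathbb M_\delta=\mathbb M_\kappa\cap V_\delta$ is a complete suborder of $\mathbb M_\kappa$. In the extension $V[G_\delta]$, the quotient is a projection of the product of a forcing adding Cohen reals and a ${<}\mu$-closed forcing.

That product is a ${<}\mu$-closed forcing followed by a c.c.c. forcing. So it is proper, and each set of fewer than $\mu$ ordinals that it adds is covered by such a set in $V[G_\delta]$. Therefore stationary subsets of $[\delta]^\omega$ in $V[G_\delta]$ remain stationary in the full extension $V[G]$. Also $\delta$, which is regular in $V[G_\delta]$ and has size $\mu$ in $V[G]$, has cofinality $\mu$ in $V[G]$.

Let $\kappa$ be weakly compact. We verify $\mathrm R(\kappa,\mu)$ in $V[G]$ by Baumgartner's argument [Ba]. Suppose that $p$ forces $\dot X\subseteq[\kappa]^\omega$ to be stationary. By the chain condition, we may take $\dot X$ and all names for functions $\kappa^{<\omega}\to\kappa$ to be subsets of $V_\kappa$. The assertion about $p$ is then $\Pi^1_1$ over $(V_\kappa,\in,\mathbb M_\kappa,\dot X,p)$.

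By weak compactness there is an inaccessible $\delta\in(\mu,\kappa)$ such that $p\in\mathbb M_\delta$ and $p$ forces in $\mathbb M_\delta$ that $\dot X\cap V_\delta$ names a stationary subset of $[\delta]^\omega$. By the preceding observations, $p$ forces in $\mathbb M_\kappa$ that $W=\delta$ witnesses reflection of $\dot X$.

So $V[G]$ satisfies $\mathrm R(\mu^+,\mu)$ and $\mu^{\aleph_0}>\mu$. Apply Lemma 1(2) and Corollary 3(1) with $\theta=\mu$. ∎

### Proof of Theorem C

Apter and Cummings [AC], using partial squares of the kind introduced by Baumgartner, show that one can preserve all supercompact cardinals while forcing GCH and the following statement.

> For every infinite cardinal $\mu$, there is a partial square on the set of ordinals below $\mu^+$ whose cofinality is safe for $\mu$.

Here a regular $\nu\le\mu$ is *safe for $\mu$* if no cardinal in $(\nu,\mu]$ is $\mu^+$-supercompact.

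Take such a model with a supercompact cardinal $\chi$. Truncate it at the first inaccessible above $\chi$, if there is one. Then for every $\mu\ge\chi$, all regular cardinals in $[\chi,\mu]$ are safe for $\mu$.

Force with $\mathrm{Col}(\omega_1,{<}\chi)$. In the extension GCH holds, $\chi=\omega_2$, and all larger cardinals are preserved. Moreover, $\mathrm R(\kappa,\omega_1)$ holds for every regular $\kappa\ge\omega_2$.

An ordinal of cofinality at least $\omega_2$ in the extension had cofinality at least $\chi$ in the ground model. So Lemma 1(3) gives an $\omega_1$-frame on $\mu^+$ for every $\mu\ge\omega_2$.

If $\mu=\aleph_\alpha$ is singular of cofinality $\omega$, then $\mu^{\aleph_0}>\mu$. By Corollary 3(1), $\mathcal L(Q_{\alpha+1})$ and all pairs $(\mu^{+n},\mu)$ with $1\le n<\omega$ are wild. By Corollary 3(2), so are the pairs $(\aleph_n,\aleph_0)$ with $2\le n<\omega$.

Under GCH, (K2) fails exactly when $\operatorname{cf}\mu=\omega$, and (K3) fails exactly when $\lambda<\mu^{+\omega}$. The pairs just shown to be wild are therefore exactly those satisfying none of (K1), (K2) and (K3). ∎

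## References

- [Ab] U. Abraham, Aronszajn trees on $\aleph_2$ and $\aleph_3$, *Ann. Pure Appl. Logic* 24 (1983).
- [AC] A. W. Apter and J. Cummings, An $L$-like model containing very large cardinals, *Arch. Math. Logic* 47 (2008).
- [Ba] J. E. Baumgartner, A new class of order types, *Ann. Math. Logic* 9 (1976).
- [Ch] C. C. Chang, A note on the two cardinal problem, *Proc. Amer. Math. Soc.* 16 (1965).
- [FMS] M. Foreman, M. Magidor and S. Shelah, Martin's Maximum, saturated ideals, and non-regular ultrafilters. Part I, *Ann. of Math.* 127 (1988).
- [F1] G. Fuhrken, Skolem-type normal forms for first-order languages with a generalized quantifier, *Fund. Math.* 54 (1964).
- [F2] G. Fuhrken, Languages with added quantifier "there exist at least $\aleph_\alpha$", in *The Theory of Models*, North-Holland, 1965.
- [Gi] M. Gitik, Nonsplitting subset of $P_\kappa(\kappa^+)$, *J. Symbolic Logic* 50 (1985).
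- [Ja] H. Jakob, Cascading variants of internal approachability, arXiv:2404.18571.
- [Jec] T. Jech, *Set Theory*, third edition, Springer, 2003.
- [Jen] R. B. Jensen, The fine structure of the constructible hierarchy, *Ann. Math. Logic* 4 (1972).
- [Ke] H. J. Keisler, Logic with the quantifier "there exist uncountably many", *Ann. Math. Logic* 1 (1970).
- [Ken] J. Kennedy, Cardinality quantifiers (reply to G. Badia), FOM mailing list, 11 January 2022.
- [Mi] W. Mitchell, Aronszajn trees and the independence of the transfer property, *Ann. Math. Logic* 5 (1972).
- [MV] M. Morley and R. Vaught, Homogeneous universal models, *Math. Scand.* 11 (1962).
- [Mo] A. Mostowski, On a generalization of quantifiers, *Fund. Math.* 44 (1957).
- [Sc] J. H. Schmerl, Transfer theorems and their applications to logics, Chapter V of *Model-Theoretic Logics*, Springer, 1985.
- [S1] S. Shelah, Reflecting stationary sets and successors of singular cardinals, *Arch. Math. Logic* 31 (1991).
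- [S2] S. Shelah, The pair $(\aleph_n,\aleph_0)$ may fail $\aleph_0$-compactness, in *Logic Colloquium '01*, Lect. Notes Log. 20 (2005); arXiv:math/0404240.
- [S3] S. Shelah, Two cardinals models with gap one revisited, *Math. Log. Q.* 51 (2005); arXiv:math/0404149.
- [To] S. Todorčević, Partitioning pairs of countable ordinals, *Acta Math.* 159 (1987).
- [V1] R. L. Vaught, The completeness of logic with the added quantifier "there are uncountably many", *Fund. Math.* 54 (1964).
- [V2] R. L. Vaught, A Löwenheim–Skolem theorem for cardinals far apart, in *The Theory of Models*, North-Holland, 1965.
- [Ve] B. Veličković, Forcing axioms and stationary sets, *Adv. Math.* 94 (1992).
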